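\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\hscr}{\mathcal{H}}
\newcommand{\htil}{\widetilde{\mathcal{H}}}
\newcommand{\dscr}{\mathcal{D}}
\newcommand{\kscr}{\mathcal{K}}
\newcommand{\tscr}{\mathcal{T}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\Aut}{\mathit{Aut}}
\newcommand{\Out}{\mathit{Out}}
\newcommand{\Inn}{\mathit{Inn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\rel}{\;\mathrm{rel}\;}
\newcommand{\uF}{\underline{F}}
\newcommand{\m}{\underline{\underline{m}}}
\newcommand{\til}{\widetilde}

\title{Geometric and residual finiteness in mapping class groups of
orientable 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

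\begin{document}
\maketitle

\section{Introduction}
\label{intro}

The mapping class group $\hscr(S)=\pi_0(\Diff(S))$ of a compact surface
has two properties that together control its torsion. It is residually
finite~\cite{Grossman}. It also acts properly and cocompactly on a complex
in which the fixed set of every finite subgroup is
contractible~\cite{JW,Mislin}; a group with such an action is said to be of
{\it type~$\uF$}. A group having both properties contains torsionfree
subgroups of finite index, and each of them is {\it geometrically finite},
meaning that it is the fundamental group of a finite aspherical complex.

We establish both properties for all compact orientable 3-manifolds. The
main result, theorem~\ref{main}, allows an arbitrary boundary pattern. The
following consequence can be stated without further definitions. In it,
$\hscr(M\rel W)$ is formed from the diffeomorphisms and isotopies that fix
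$W$ pointwise.

\bigskip
\noindent{\bf Corollary \ref{relW}} {\em Let $M$ be a compact orientable
3-manifold and let $W$ be any compact subsurface of $\partial M$, possibly
empty. Then $\hscr(M\rel W)$ is residually finite and of type $\uF$. In
particular it has torsionfree subgroups of finite index, and all of them are
geometrically finite.}
\bigskip

McCullough~\cite{jdg} found a geometrically finite subgroup of finite index
in $\hscr(M)$ when $M$ is irreducible and sufficiently large. Hong and
McCullough~\cite{HM} showed that if $M$ is Haken and $\partial M-W$ is
incompressible, or more generally if $M$ is Haken with a useful boundary
pattern, then the mapping class group is virtually torsionfree and acts
properly and cocompactly on a contractible complex. We remove these
hypotheses on the manifold and its boundary. Our conclusion is also stronger
in their setting, since the action can be taken simplicial and has
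contractible fixed sets.

The assertion that $\hscr(M)$ is always virtually geometrically finite is one
of seven conjectures of McCullough, recorded as problem~3.49 of~\cite{K}. For
orientable manifolds the other six were proven in~\cite{HM2}, and this one
in special cases. Corollary~\ref{relW} settles it for all orientable
manifolds. We prove nothing about nonorientable ones. For reducible $M$, the
general finiteness results previously available were finite presentability
of $\hscr(M)$~\cite{HatMcC} and the theorems of Boyd, Bregman, and
Steinebrunner on $B\Diff(M)$~\cite{BBS}; see the survey~\cite{Survey}.
Residual finiteness was known for $\Out(\pi_1(M))$~\cite{AMS}, and hence for
$\hscr(M)$ when $M$ is closed and irreducible or, by~\cite{BBP}, a connected
sum of copies of $S^1\times S^2$. Other special cases are considered
in~\cite{Giulini}.

To obtain type $\uF$ we start from the structure theory of~\cite{HM} and use
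two complexes. The first is a version of the disc complex of~\cite{jdg}. Its
fixed sets were shown to be contractible for handlebodies by Hensel, Osajda,
and Przytycki~\cite{HOP}, and we treat the general case. The second is the
spine of the outer space of Guirardel and Levitt~\cite{GL1}, which was used
for finiteness properties of outer automorphism groups in~\cite{GL1,DS}.
For closed manifolds, Bregman and Tshishiku~\cite{BT} recently identified
its vertices with sphere systems.

The main obstacle to virtual torsionfreeness is the finite normal subgroup
generated by twists about 2-spheres. A finite kernel can destroy this
property~\cite{Schneebeli}, and some of these twists are homotopic to the
identity without being isotopic to it~\cite{Hendriks,FW}. We detect all of
them in finite quotients. To do so we refine the splitting map
of~\cite{BBS2} so that it carries spin structures and finite coverings, and
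then use spin bordism classes of mapping tori.

Sections~\ref{patterns} through~\ref{spheres} contain the preliminary
material on patterns, groups, surfaces, and spheres. Type $\uF$ is proven
for irreducible manifolds in section~\ref{irreducible} and in general in
section~\ref{reducible}. Section~\ref{twists} concerns sphere twists, and
the final section proves residual finiteness and the main theorem.

\section{Boundary patterns}
\label{patterns}

Manifolds are smooth. Unless we say otherwise, 3-manifolds are compact,
connected, and orientable, and we use the Geometrization Theorem freely
(see~\cite{AFW}). The group of diffeomorphisms of $M$ that preserve each of
the subsets $A,B,\ldots$ and fix $W$ pointwise is
$\Diff(M,A,B,\ldots\rel W)$, and its group of path components is
$\hscr(M,A,B,\ldots\rel W)$. We write $\til M$ for the universal cover, and
$M|S$ for the result of cutting along a two-sided surface $S$. The
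components of $M|S$ are called {\it pieces}.

A boundary pattern $\m$ in the sense of Johannson~\cite{Joh} is a finite set
of compact connected surfaces in $\partial M$, any $i$ of which meet in a
possibly empty $(3-i)$-manifold. The union $\Gamma$ of their boundaries is a
disjoint union of finitely many circles and finite trivalent graphs. We call
any subset $\Gamma\subset\partial M$ of this form a {\it pattern}, and the
components of $\partial M-\Gamma$ its {\it faces}. Each vertex is modelled on
three rays at equal angles, so that the smooth and piecewise linear mapping
class groups agree. The group $\hscr(M,\m)$ of~\cite{HM}, formed from the
diffeomorphisms that permute the elements of $\m$, is a subgroup of finite
index in $\hscr(M,\Gamma)$. When $M$ is cut or capped off, we keep the letter
$\Gamma$ for the part of the pattern that lies on each resulting manifold.

If its elements cover $\partial M$, then $\m$ is {\it complete}. A complete
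$\m$ is {\it useful} if every simple closed curve in $\partial M$ that bounds
a disc in $M$ and crosses $\Gamma$ in at most three points also bounds a disc
in $\partial M$ meeting $\Gamma$ in the cone on those points.

\begin{lemma}\label{reltrick}
For each compact subsurface $W\subset\partial M$ there is a pattern $\Gamma$
such that $\hscr(M\rel W)$ is a subgroup of finite index in
$\hscr(M,\Gamma)$.
\end{lemma}

\begin{proof}
This is the device of proposition~7.8 of~\cite{HM}. Choose $\Gamma\subset W$
without circle components, containing $\partial W$, and cutting $W$ into
discs. The Alexander trick, applied first to the edges and then to the discs,
identifies $\hscr(M\rel W)$ with the group of classes that preserve each edge
and each of these discs together with their orientations.
\end{proof}

We will use the following standard facts. A surface has {\it finite type} if
it is the complement of a finite set in a closed surface.
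\begin{enumerate}
\item[(S1)] Let $S$ be an orientable surface of finite type. The group
$\pi_1(\Diff(S))$ is finitely generated abelian, and is trivial if $S$ is
connected and $\chi(S)<0$. If a closed 1-manifold $C\subset S$ has no
null-homotopic component and meets no torus component of $S$, then the space
of submanifolds isotopic to $C$ is simply connected~\cite{Gramain}.
\item[(S2)] In an irreducible 3-manifold, the space of systems of disjoint
discs having the same boundary as a given system is
contractible~\cite{Hat76,Hat83}. A diffeomorphism of $S^2$ extends over the
ball, uniquely up to isotopy relative to $S^2$.
\item[(S3)] The mapping class group of a closed irreducible non-Haken
3-manifold is finite, as are those of $S^1\times S^2$ and
$\RP^3\#\RP^3$~\cite{HM2,Survey}.
\item[(S4)] Suppose a group acts cocompactly on a tree which has no vertex of
valence one and is neither a point nor a line. Then the identity is the only
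automorphism commuting with the action. (Such an automorphism has bounded
displacement, so it fixes every end, and therefore every branch point.)
\end{enumerate}

\section{Groups of type $\uF$}
\label{groups}

A {\it model} for a group $G$ will mean a $G$-CW complex with finite
stabilizers in which every finite subgroup has contractible fixed set. Thus a
model is a classifying space for proper actions, and $G$ has type $\uF$ when
it has a model with finitely many orbits of cells. Models always exist and
are unique up to equivariant homotopy equivalence. By simplicial
approximation, a cocompact model can be replaced by a cocompact simplicial
one. Virtually polycyclic groups, word-hyperbolic groups, and the groups
$\GL(n,\Z)$ have type $\uF$. See~\cite{Luck} for this background.

The next lemma is the transitivity principle of L\"uck and
Weiermann~\cite{LW}.

\begin{lemma}\label{transitivity}
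Let $X$ be a cocompact $G$-CW complex in which every finite subgroup has
contractible fixed set. If the cell stabilizers have type $\uF$, then so
does $G$.
\end{lemma}

\begin{proof}
If $E$ is a model for $G$, then so is $X\times E$. It is built from finitely
many blocks $G\times_H(D^n\times E)$, where $H$ is a cell stabilizer. Replace
$E$ in each block by an $H$-homotopy equivalent cocompact complex, working
upward through the skeleta of $X$.
\end{proof}

The lemma applies to cocompact actions on trees. It also shows that a group
which is hyperbolic relative to finitely many virtually polycyclic subgroups
has type $\uF$. Indeed, by~\cite{MPP} such a group has a cocompact classifying
space for the family of finite and parabolic subgroups.

\begin{lemma}\label{closure}
Type $\uF$ passes to subgroups of finite index, to finite direct products,
to wreath products $G\wr S_n$ with symmetric groups, and to the groups
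$N_G(F)/F$ for finite subgroups $F\subset G$.
\end{lemma}

\begin{proof}
The first two assertions are clear. Take a cocompact model $X$ that is the
order complex of a poset. Then $X^n$ is the order complex of the product
poset. The fixed set in $X^n$ of a finite subgroup of $G\wr S_n$ is a product
of fixed sets in $X$, one for each orbit on $\{1,\ldots,n\}$. Finally, $X^F$
is a model for $N_G(F)/F$. It is cocompact because $(G/H)^F$ has finitely
many $N_G(F)$-orbits when $H$ is finite.
\end{proof}

The mapping class group of a disconnected manifold is a product of wreath
products of those of its components, so it has type $\uF$ whenever they do.

Call a homomorphism {\it thin} if its kernel is virtually polycyclic and its
image has finite index. Compositions of thin homomorphisms are thin.

\begin{proposition}\label{extension}
Let $Q$ have type $\uF$, and let $G\to Q$ have image of finite index. If the
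preimage of each finite subgroup has type $\uF$, then so does $G$. This holds
in particular if $G\to Q$ is thin.
\end{proposition}

\begin{proof}
Apply lemma~\ref{transitivity} to a cocompact model for $Q$.
\end{proof}

\begin{lemma}\label{vtf}
A residually finite group of type $\uF$ is virtually torsionfree, and each of
its torsionfree subgroups of finite index is geometrically finite.
\end{lemma}

\begin{proof}
Each finite subgroup fixes a cell of a cocompact model, so there are finitely
many conjugacy classes of nontrivial torsion elements. A finite quotient in
which all of them survive has torsionfree kernel. Any torsionfree subgroup of
finite index acts freely and cocompactly on the model.
\end{proof}

\section{2-manifolds}
\label{surfaces}

A semialgebraic set with a semialgebraic action of a finite group deformation
retracts equivariantly to a finite equivariant complex~\cite{PS}. Lifting the
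retraction gives the following principle. Suppose that $G$ acts properly on a
manifold $Y$ and that a normal subgroup $\Lambda$ of finite index acts
freely. If $Y/\Lambda$ is a complex quasi-projective variety on which
$G/\Lambda$ acts by algebraic or conjugate-algebraic maps, then $Y$
deformation retracts equivariantly to a cocompact $G$-CW complex.

For orientation-preserving mapping classes, the next lemma is
in~\cite{JW,Mislin}.

\begin{lemma}\label{surfacemcg}
If $S$ is a surface of finite type, orientable or not, then $\hscr(S)$ has
type $\uF$.
\end{lemma}

\begin{proof}
We may assume that $S$ is connected. If $\chi(S)\geq0$, the group is finite
or $\GL(2,\Z)$. Let $\chi(S)<0$ and suppose $S$ is orientable. The fixed set
of a finite subgroup in the Teichm\"uller space $\tscr(S)$ is
nonempty~\cite{Kerckhoff}. It is the Teichm\"uller space of a quotient
orbifold, so it is contractible. The principle above applies with $\Lambda$
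the pure orientation-preserving subgroup of level three.

If $S$ is nonorientable, let $\iota$ be the involution of its orientation
cover $S'$. Then $\hscr(S)$ is the normalizer of $\langle\iota\rangle$ in
$\hscr(S')$ modulo $\langle\iota\rangle$ (see~\cite{BC}; with or without
punctures this follows from the uniqueness of Teichm\"uller maps). Now use
lemma~\ref{closure}.
\end{proof}

\begin{lemma}\label{braid}
Let $S$ be an orientable surface of finite type, not necessarily connected,
and let $X\subset S$ be finite. The preimage $G\subset\hscr(S,X)$ of a finite
subgroup $F\subset\hscr(S)$ has type $\uF$.
\end{lemma}

\begin{proof}
We may assume that $G$ maps onto $F$. Use elements of $G$ to identify the
components of $S$ in each $F$-orbit. This makes $G$ a subgroup of finite
index in a product of wreath products of groups of the same kind for
connected surfaces. So assume that $S$ is connected and $X\neq\emptyset$. If
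$\hscr(S)$ is finite, then $G$ has finite index in $\hscr(S-X)$ and
lemma~\ref{surfacemcg} applies.

Otherwise $S$ is a torus or $\chi(S)<0$. Choose a marked Riemann surface
$R\in\tscr(S)$ fixed by $F$, and let $Y$ be the fiber over $R$ of the
forgetful map $\tscr(S-X)\to\tscr(S)$. Given a marking $\phi\colon S\to R'$,
let $h\colon R'\to R$ be the Teichm\"uller map compatible with the markings.
Sending $\phi$ to $h\phi$ defines a retraction $\tscr(S-X)\to Y$. (For the
torus $h$ is affine, and its ambiguity by translations has no effect.) The
retraction is $G$-equivariant, because $F$ acts on $R$ by conformal or
anticonformal maps and Teichm\"uller maps are unique. So for finite
$L\subset G$, the set $Y^L$ is a retract of the contractible set
$\tscr(S-X)^L$.

Let $\Lambda\subset G$ consist of the classes that are trivial in $F$ and fix
each point of $X$. It acts freely on $Y$. The quotient is the space of
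ordered configurations of $|X|$ points in $R$, taken modulo translations if
$R$ is a torus. The principle above completes the proof.
\end{proof}

\begin{lemma}\label{surfacerf}
For any pattern $\Gamma$, the group $\hscr(\partial M,\Gamma)$ is residually
finite.
\end{lemma}

\begin{proof}
It suffices to treat one component $S$ of $\partial M$. Let $C$ be the union
of the circle components of $\Gamma\cap S$, and $W$ a regular neighborhood of
its other components. Let $X$ contain one point from each disc face bounded
by a circle of $C$. Then $\hscr(S,C\rel W\cup X)$ is a subgroup of finite
index in $\hscr(S,\Gamma)$, and no circle of $C$ is null-homotopic in
$S-(W\cup X)$. If this last surface is a torus, the group is virtually cyclic
or $\GL(2,\Z)$. Otherwise, by (S1), it injects into $\hscr(S\rel W\cup X)$.
This is a product of mapping class groups of surfaces with boundary and
marked points, and these are residually finite by Grossman's
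theorem~\cite{Grossman}.
\end{proof}

\section{Systems of 2-spheres}
\label{spheres}

Put $\pi=\pi_1(M)$. A finite union $\Sigma$ of disjoint 2-spheres in the
interior of $M$ is a {\it complete system} if the pieces of $M|\Sigma$ become
irreducible when the boundary spheres coming from $\Sigma$ are capped with
balls. The capped pieces other than $S^3$ are the {\it summands}
$P_1,\ldots,P_n$. Each sphere in $\partial M$ contributes a summand that is a
ball. The usual proof of uniqueness of the prime
decomposition~\cite{HatNotes} passes between any two complete systems through
complete systems, adding or deleting spheres at each step. So the pairs
$(P_i,\Gamma)$ and the conjugacy classes of the subgroups
$A_i=\pi_1(P_i)\subset\pi$ do not depend on $\Sigma$.

A complete system is {\it reduced} if no piece bounded entirely by spheres
from $\Sigma$ is a ball or $S^2\times I$. We call $S^1\times S^2$ and
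$\RP^3\#\RP^3$ {\it exceptional}, and assume in this section that $M$ is not
exceptional.

The interior $U$ of $\til M$ is simply connected. Therefore
$\pi_2(M)=H_2(U)=H^1_c(U)$ is the group of locally constant integer-valued
functions on the ends of $U$, modulo constants. An oriented sphere in $U$
corresponds to the characteristic function of the ends on one side of it.

\begin{lemma}\label{lifts}
Let $\Sigma$ be a reduced complete system. No lift of one of its spheres is
null-homologous in $\til M$. Two distinct lifts are homologous up to sign
only if they bound a lifted piece $S^2\times I$ covering a once-punctured
$\RP^3$. In particular, distinct spheres of $\Sigma$ are not homotopic.
\end{lemma}

\begin{proof}
A null-homotopic sphere bounds a ball, and an innermost one would bound a
piece that is a ball. If two lifts are homologous up to sign, the region
between them is compact and misses $\partial\til M$. Every other lifted
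sphere in this region must then separate the two, so each lifted piece in it
is $S^2\times I$. Since $\Sigma$ is reduced, each of these covers a
once-punctured $\RP^3$. Two of them can be adjacent only if
$M=\RP^3\#\RP^3$.
\end{proof}

\begin{theorem}[Laudenbach]\label{laudenbach}
If the spheres of two reduced complete systems can be matched in homotopic
pairs, then the systems are ambiently isotopic relative to $\partial M$.
\end{theorem}

\begin{proof}
Homotopic imbedded 2-spheres in an orientable 3-manifold are
isotopic~\cite{Lau73,Lau74}. We recall how to pass to systems. Suppose the
two systems already share a subsystem $\Sigma_0$, and let $S,S'\subset\til M$
be homologous lifts of the next pair. If a lift $S_0$ of a sphere of
$\Sigma_0$ separated them, then $S$ would be homologous to a multiple of
$S_0$. Since both classes are characteristic functions, the multiple would be
$0$ or $\pm1$, contrary to lemma~\ref{lifts}.

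So $S$ and $S'$ lie in one lifted piece $\til N$ of $M|\Sigma_0$. A compact
3-chain in $U$ with boundary $S-S'$ has constant multiplicity on each
component of $U-\til N$. Each such component contains an end, so the
multiplicity is zero. Thus $S$ and $S'$ are homologous, hence homotopic, in
$\til N$. Apply the theorem for one sphere in $N$, and continue.
\end{proof}

The {\it twist} about a sphere is supported in a collar $S^2\times[0,1]$,
where it rotates $S^2\times\{t\}$ through the angle $2\pi t$. Its square is
isotopic to the identity within the collar. Call a diffeomorphism $f$ of $M$
{\it null} if it preserves orientation and has a lift $\til f$ that commutes
with $\pi$ and is the identity on $\partial\til M$. The next result is a form
of a known theorem (see proposition~2.1 of~\cite{HW}). We give the proof
because we need its last sentence.

\begin{theorem}\label{kernel}
Let $\Sigma$ be a reduced complete system. Every null diffeomorphism $f$ is
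isotopic relative to $\partial M$ to a product of twists about spheres of
$\Sigma$. If $f(\Sigma)=\Sigma$, the isotopy may be chosen to preserve
$\Sigma$.
\end{theorem}

\begin{proof}
The lift $\til f$ moves points a bounded distance and fixes
$\partial\til M$, so it fixes every end of $U$ and acts trivially on
$H_2(U)$. By theorem~\ref{laudenbach} we may assume $f(\Sigma)=\Sigma$. By
lemma~\ref{lifts}, $\til f$ preserves each lifted sphere and its orientation.
(It cannot interchange the two boundary spheres of a piece $S^2\times I$,
since that would change the sign of their class.) After an isotopy preserving
$\Sigma$, then, $f$ is the identity near $\Sigma$ and is null on each piece
$N$. It remains to show that $f|_N$ is isotopic relative to $\partial N$ to a
product of twists about the boundary spheres coming from $\Sigma$.

Cap these spheres with balls $D_1,\ldots,D_k$ to get an irreducible manifold
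$P$, and extend $f$ by the identity. Suppose $\partial P\neq\emptyset$. Then
$P$ is aspherical, so $f$ is homotopic to the identity relative to
$\partial P$. It is therefore isotopic to the identity relative to
$\partial P$~\cite{Wald,Lau74}. The lifted isotopy joins the identity to
$\til f$, so the center of each $D_j$ traces a null-homotopic loop. The space
of $k$ distinct ordered points of $P$ with oriented frames has fundamental
group $\pi_1(P)^k\times(\Z/2)^k$, and the second factor produces the twists.
This proves the assertion.

Suppose $P$ is closed. By proposition~2.1 of~\cite{HW}, a diffeomorphism that
fixes a ball and induces the identity on the fundamental group based there is
isotopic, relative to the ball, to a power of the twist about its boundary.
Apply this to $D_1$, or to an auxiliary ball if $k=0$, and treat the other
balls as before.
\end{proof}

\section{Irreducible manifolds}
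\label{irreducible}

Throughout this section $P$ is irreducible. We take the following from Hong
and McCullough. It collects propositions~5.1 and~5.2, results~6.1
through~6.4, and propositions~7.1, 7.5, and~7.6 of~\cite{HM}, together with
the {\it Sol} case noted in the proof of their theorem~7.7.

\begin{theorem}[\cite{HM}]\label{structure}
Let $P$ be Haken, with a complete and useful boundary pattern $\m$. Then
$\hscr(P,\m)$ has a thin homomorphism to a finitely generated virtually free
group (possibly finite), to $\GL(3,\Z)$, or to a product of two mapping class
groups of surfaces with boundary pattern. These surfaces are complements of
finite interior sets in compact surfaces, and may be empty, disconnected, or
nonorientable.
\end{theorem}

For such a surface $B$, restriction to the interior is a thin homomorphism to
$\hscr(B-\partial B)$, since its kernel is virtually generated by boundary
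twists. By lemma~\ref{surfacemcg} and proposition~\ref{extension}, the groups
$\hscr(P,\m)$ in theorem~\ref{structure} have type $\uF$.

\begin{proposition}\label{injective}
If each face of $\Gamma$ is $\pi_1$-injective in $P$, then $\hscr(P,\Gamma)$
has type $\uF$.
\end{proposition}

\begin{proof}
For closed $P$, use theorem~\ref{structure} or (S3). If $P$ is a ball, the
faces are simply connected and the group is finite. Otherwise $P$ is Haken,
$\pi_1(P)$ is torsionfree, and $\partial P$ contains no sphere. No circle
component of $\Gamma$ is null-homotopic in $P$, for then the faces on both
sides of it would be discs.

Let $W$ be a regular neighborhood of $\Gamma$ in $\partial P$. Divide the
annulus around each circle component into three parallel annuli. Let $W_1$ be
the rest of $W$, and triangulate it by a barycentric subdivision $K$. Then
$K$ is a flag complex and $\partial W_1$ is a full subcomplex. Let $\m$
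consist of the annuli, the 2-cells dual to the vertices of $K$, and the
closures of the components of $\partial P-W$. Denote its pattern by
$\Gamma'$.

We check that $\m$ is useful. A simple closed curve $\gamma$ crossing
$\Gamma'$ at most three times lies in the interior of the union $V$ of one,
two, or three mutually adjacent elements of $\m$. By the choice of $K$, a
union of two or three such elements is a disc, or a component of
$\overline{\partial P-W}$ with a disc attached along one arc, or one element
with an annulus attached as a collar. In every case $V$ is
$\pi_1$-injective, and $\Gamma'$ meets its interior in the empty set, an open
arc, an open tripod, or an essential circle. If $\gamma$ bounds a disc in
$P$, then it bounds one in $V$, and this disc meets $\Gamma'$ in the required
cone.

The diffeomorphisms of $(P,\Gamma)$ induce a finite group $A$ of symmetries
of the ribbon graph $W_1$. Let $A$ act on $W_1$, and choose $K$ to be
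invariant. By uniqueness of regular neighborhoods, $\hscr(P,\Gamma)$ can be
computed using only the diffeomorphisms and isotopies that preserve the
subdivided annuli and agree on $W_1$ with elements of $A$. The Alexander
trick, as in lemma~\ref{reltrick}, now identifies it with a subgroup of
finite index in $\hscr(P,\m)$.
\end{proof}

A {\it meridian} is a simple closed curve in a face that is null-homotopic in
$P$ but not in the face. Let $\dscr$ be the complex whose vertices are the
isotopy classes of meridians in $\partial P-\Gamma$, and whose simplices are
the sets of classes with disjoint representatives. It is a
finite-dimensional flag complex. By the Loop Theorem it is empty exactly when
proposition~\ref{injective} applies. If a torus face contains a meridian,
then $P$ is a solid torus, $\Gamma=\emptyset$, and $\dscr$ is a point.

\begin{proposition}\label{discs}
If $\dscr\neq\emptyset$, then $\dscr^F$ is contractible for each finite
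subgroup $F\subset\hscr(P,\Gamma)$.
\end{proposition}

\begin{proof}
Suppose some meridian is peripheral in its face. The peripheral meridians
then span an invariant simplex that is joined to every simplex, so $\dscr^F$
contracts linearly to its barycenter. We may therefore assume that no
meridian is peripheral or lies in a torus face. Let $S$ be the union of the
faces that contain meridians. By~\cite{Kerckhoff}, $F$ acts by isometries of
a complete hyperbolic metric of finite area on $S$. We represent meridians by
geodesics.

Let $\til S$ be the preimage of $S$ in $\partial\til P$. Since $\til P$ is
simply connected, any two transverse closed curves in $\til S$ cross an even
number of times. So $\til S$ is planar. Since $\pi_1(P)$ is torsionfree and
no meridian is peripheral, each essential loop in $\til S$ is homotopic to a
closed geodesic.

We first find a fixed point, by a shortest curve argument in the manner of
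Maskit~\cite{Maskit}. Let $\ell$ be the least length of a closed geodesic in
$\til S$. A closed geodesic of length $\ell$ is simple, since a proper
subloop would be essential and shorter. If two of them crossed, they would
cross at two points. The shorter arc of each between these points would form
an essential loop with corners and of length at most $\ell$, which is
impossible. So these geodesics project to disjoint simple geodesics in $S$,
which are meridians because $\pi_1(P)$ is torsionfree. Their union $\sigma$
is $F$-invariant.

The set $\dscr^F$ is a flag complex whose vertices are the $F$-orbits of
meridians that consist of disjoint curves. The {\it weight} of such a vertex
is the number of times one of its curves crosses $\sigma$. The vertices of
weight zero span a cone, with any orbit in $\sigma$ as apex. Let $V$ be a
finite set of vertices of positive total weight. We will find $v\in V$ and a
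vertex $v'$ of smaller weight such that every member of $V$ equal or adjacent
to $v$ is equal or adjacent to $v'$. Moving $v$ to $v'$ then deforms the
subcomplex spanned by $V$ into one of smaller total weight. By induction
every finite subcomplex is null-homotopic in $\dscr^F$, which proves the
proposition.

Call an arc of $\sigma$ a {\it wave} for a meridian $a$ if it is transverse
to $a$ and has a lift with both endpoints on the same lift of $a$. By parity,
every meridian that crosses $\sigma$ has a wave. Among all waves for curves
occurring in $V$ choose a shortest one $\beta$, say for the curve $a$ of $v$.
Let $\til\beta$ be a lift, with endpoints on $\til a$. Its interior misses
$\til a$ by minimality, so it forms a closed curve with an arc of $\til a$.
Any lift of a curve of $V$ that misses $\til a$ crosses this closed curve an
even number of times. It must therefore miss $\til\beta$, or there would be a
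shorter wave. Thus the interior of $\beta$ misses $v$, and $\beta$ misses all
members of $V$ adjacent to $v$. The same holds for each $F$-translate of
$\beta$.

Let $N$ be a small invariant regular neighborhood of $v\cup F\beta$. The
component containing $a$ is a neighborhood of $a$ and some waves for $a$, so
it lifts homeomorphically to $\til S$. Hence it is planar, and its boundary
curves are null-homotopic in $P$. Cut it along $a$, and let $N^+$ be the half
containing $\beta$. If $N^+$ contains $k\geq1$ waves, then its boundary
curves other than $a$ meet $\sigma$ in a total of $|a\cap\sigma|-2k$ points.
Since $a$ is a product of conjugates of these curves, one of them, $c$, is
essential in $S$. The orbit of $c$ lies in $\partial N$, and is the required
vertex $v'$.
\end{proof}

\begin{theorem}\label{irrthm}
For irreducible $P$ and any pattern $\Gamma$, the group $\hscr(P,\Gamma)$ has
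type $\uF$.
\end{theorem}

\begin{proof}
For a component $S$ of $\partial P$, let $g(S)$ be its genus and $n(S)$ the
number of components of $\Gamma\cap S$. We induct on
$$c(P)=\sum_S\max\{0,\;2g(S)+2n(S)-1\}\ .$$
When we cut along a disc whose boundary lies in a face, we add nothing to the
pattern. If the boundary is a meridian, the cut lowers $c$. If not, it merely
splits off a ball with empty pattern. By proposition~\ref{injective} we may
assume $\dscr\neq\emptyset$. We may also exclude the solid torus with empty
pattern, whose group is virtually cyclic. For a simplex $\sigma$ of $\dscr$,
let $\Delta_\sigma$ be a system of disjoint discs bounded by its curves. By
proposition~\ref{discs} and lemma~\ref{transitivity}, applied to the
barycentric subdivision, it suffices to show that $\dscr$ has finitely many
orbits of simplices and that their stabilizers have type $\uF$.

Cut $P$ repeatedly along meridian discs until none remain, and discard all
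balls with empty pattern. We claim that the resulting manifold with pattern,
$P_0$, is independent of the choices up to diffeomorphism. By induction on
$c$, it depends only on the first meridian used. Disjoint first meridians
give the same result, since we can cut along both. As $\dscr$ is connected,
the claim follows. Consequently each triple $(P,\Gamma,\Delta_\sigma)$ is
obtained from $P_0$ and a bounded number of balls by successively attaching
at most $c(P)+\dim\dscr+1$ one-handles along discs in faces, with
$\Delta_\sigma$ the cocores of the last handles. There are finitely many such
triples up to diffeomorphism, hence finitely many orbits.

By (S1) and (S2), the stabilizer of $\sigma$ is
$\hscr(P,\Gamma,\Delta_\sigma)$. Put $P'=P|\Delta_\sigma$, and let
$X\subset\partial P'$ consist of the centers of the copies of the discs.
Cutting defines a homomorphism from the stabilizer to $\hscr(P',\Gamma,X)$.
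It is thin: its image contains all orientation-preserving classes that fix
$X$ pointwise, and its kernel is generated by the commuting twists about the
discs. Next, the forgetful map $\hscr(P',\Gamma,X)\to\hscr(P',\Gamma)$ has
image of finite index, and its target has type $\uF$ by induction. By
proposition~\ref{extension}, it remains to treat the preimage $G$ of a finite
subgroup $F\subset\hscr(P',\Gamma)$.

Put $S'=\partial P'-\Gamma$, and let $G'\subset\hscr(S',X)$ be the preimage
of the image of $F$ in $\hscr(S')$. Both $G$ and $G'$ contain the image of
the braid group of $X$ in $S'$ with finite index. The kernel of the map from
the braid group to $G'$ is a quotient of $\pi_1(\Diff(S'))$. So by (S1) the
restriction $G\to G'$ is thin, and lemma~\ref{braid} completes the proof.
\end{proof}

\section{Reducible manifolds}
\label{reducible}

We first deal with punctures. In this section $F$ denotes a finite subgroup
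of the image of $\hscr(M)$ in $\Out(\pi)$, and $\widehat F$ its preimage in
$\Aut(\pi)$. Thus $\widehat F$ contains $\Inn(\pi)$ with finite index. Recall
that the center of $\pi$ is finitely generated~\cite{AFW}.

\begin{lemma}\label{finiteext}
If $M$ is irreducible, then each $\widehat F$ has type $\uF$.
\end{lemma}

\begin{proof}
This is clear if $\pi$ is virtually polycyclic, so assume that it is not.
Suppose $M$ is Seifert-fibered. The fiber generates a characteristic cyclic
subgroup with word-hyperbolic quotient, and the center is either this
subgroup or trivial. So every finite extension of $\pi$ or of $\Inn(\pi)$ has
type $\uF$. Suppose next that the interior of $M$ is hyperbolic. Then $\pi$
is hyperbolic relative to its maximal $\Z^2$ subgroups. Every finite
extension of $\pi$ is therefore hyperbolic relative to virtually abelian
subgroups~\cite{Drutu}, and so has type $\uF$.

When $M$ is not Seifert-fibered we have $\Inn(\pi)=\pi$. In the remaining
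case, a nonempty system of tori, unique up to isotopy, cuts $M$ into
Seifert-fibered and hyperbolic pieces~\cite{HatNotes,AFW}. Each element of
$\widehat F$ is induced by a diffeomorphism preserving these tori, so it is
realized by an automorphism of the dual tree, which is unique by (S4). Thus
$\widehat F$ acts cocompactly on the tree. Its stabilizers are finite
extensions of the groups of the tori and of the pieces, and
lemma~\ref{transitivity} applies.
\end{proof}

\begin{lemma}\label{punctures}
Suppose that $\hscr(M,\Gamma)$ and all the groups $\widehat F$ have type
$\uF$. Then so does $\hscr(M,\Gamma,X)$, for each finite set $X$ in the
interior of $M$.
\end{lemma}

\begin{proof}
Let $k=|X|$. Let $G\subset\hscr(M,\Gamma,X)$ be the preimage of a finite
subgroup of $\hscr(M,\Gamma)$, and $F$ its image in $\Out(\pi)$. Identify the
fundamental groups at the points of $X$ with $\pi$ by choosing paths. The
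action on these groups gives a homomorphism $G\to\widehat F\wr S_k$. The
space of ordered configurations of $k$ points in $M$ has fundamental group
$\pi^k$, whose image in $G$ has finite index. The composite
$\pi^k\to\widehat F\wr S_k$ is the natural map onto $\Inn(\pi)^k$, which has
finitely generated abelian kernel. So $G\to\widehat F\wr S_k$ is thin. Apply
proposition~\ref{extension} twice.
\end{proof}

For the next two lemmas, assume that $M$ is reducible, is not exceptional,
and has no spheres in its boundary. Then $\pi=A_1*\cdots*A_n*L$, where $L$ is
free and each $A_i$ is nontrivial, and $\pi$ is not virtually cyclic. A
{\it Grushko tree} is a minimal simplicial $\pi$-tree without inversions,
with trivial edge stabilizers, whose nontrivial vertex stabilizers are
exactly the conjugates of the $A_i$, and whose other vertices have valence at
least three. Up to equivariant isomorphism these trees form a poset under
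collapsing of edges. Its order complex $\kscr$ is the spine of the outer
space of the decomposition~\cite{GL1}, and $\hscr(M,\Gamma)$ acts on it.

\begin{lemma}\label{spine}
Each fixed set $\kscr^F$ is contractible.
\end{lemma}

\begin{proof}
Hensel and Kielak (corollary~6.1 of~\cite{HK}) proved that a finite group of
outer automorphisms of a finitely generated group fixes a point in the outer
space of its Grushko decomposition. Our factors may be decomposable or
infinite cyclic, so we apply this to
$$\Pi=(A_1\times\langle t_1\rangle)*\cdots*(A_n\times\langle t_n\rangle)*L\ ,$$
where each $t_i$ has infinite order. An automorphism of $\pi$ carrying $A_i$
to $gA_jg^{-1}$ extends to $\Pi$ by $t_i\mapsto gt_jg^{-1}$. This is well
defined because $A_j$ is its own normalizer, and it respects composition and
inner automorphisms. So $F$ fixes a tree in the outer space of $\Pi$. Its
minimal $\pi$-subtree has trivial edge stabilizers, and the retraction
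$\Pi\to\pi$ shows that the nontrivial vertex stabilizers are the conjugates
of the $A_i$. Erasing superfluous vertices gives a Grushko tree fixed by $F$.

Let $\mathcal E$ be the deformation space of all minimal metric simplicial
$\pi$-trees having the same elliptic subgroups as the Grushko trees. It is
irreducible, since $\pi$ is not virtually cyclic. By theorem~8.3
of~\cite{GL2}, a nonempty fixed set of a finitely generated subgroup of
$\Out(\pi)$ in such a space is contractible in the weak topology.

In a tree of $\mathcal E$, consider a component of the union of the edges
with nontrivial stabilizer. The stabilizers of its edges all lie in one
conjugate of one $A_i$, and hence so does the stabilizer of the component.
Collapsing these components therefore retracts $\mathcal E$ equivariantly to
outer space, which in turn retracts equivariantly to $\kscr$. So $\kscr^F$ is
a retract of the contractible space $\mathcal E^F$.
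\end{proof}

The tree $T_\Sigma$ dual to the preimage in $\til M$ of a reduced complete
system $\Sigma$ is a Grushko tree. For closed $M$, the next lemma is due to
Bregman and Tshishiku~\cite{BT}. The proof here uses the binding tie argument
of Stallings~\cite{Stallings}.

\begin{lemma}\label{dictionary}
Sending $\Sigma$ to $T_\Sigma$ is a bijection from the isotopy classes of
reduced complete systems to the vertices of $\kscr$.
\end{lemma}

\begin{proof}
Let $T$ be a Grushko tree. The stabilizer of a component of $\partial\til M$
is a nontrivial subgroup of a conjugate of some $A_i$, so it fixes exactly
one vertex of $T$. There is an equivariant map $\til M\to T$ sending each
boundary component to its vertex, and any two such maps are equivariantly
homotopic relative to the boundary.

Suppose $T_\Sigma=T_{\Sigma'}=T$. Take such a homotopy between the two
collapsing maps, transverse to the midpoints of the edges. The preimage of a
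midpoint is compact, because edge stabilizers are trivial. It is a homology
between corresponding lifted spheres, so $\Sigma$ and $\Sigma'$ are isotopic
by theorem~\ref{laudenbach}.

For surjectivity, pull back the midpoints by a map $\til M\to T$ as above.
This gives a closed two-sided surface $\Sigma\subset M$ and an equivariant
labelling of the lifted pieces by vertices of $T$, with adjacent pieces
receiving adjacent labels. We can compress $\Sigma$ and retain such a
labelling, by giving a neighborhood of the compressing disc the label from
the other side. Each component of $\Sigma$ has trivial image in $\pi$, so by
the Loop Theorem we may assume that all components are spheres. Choose such a
labelled system with as few spheres as possible.

Suppose two boundary spheres of one lifted piece lie over the same edge of
$T$. They cover different spheres of $\Sigma$, since that edge has trivial
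stabilizer. Join them by an arc in the piece whose image in $M$ is imbedded,
and tube along this image. This gives a labelled system with fewer spheres, a
contradiction. So $T_\Sigma\to T$ is locally injective, hence injective, and
it is surjective because $T$ is minimal. The group of each piece is now
trivial or conjugate to some $A_i$. It is not split when $\Sigma$ is enlarged
to a complete system, so each capped piece is irreducible. The valence
condition on $T$ shows that $\Sigma$ is reduced.
\end{proof}

\begin{theorem}\label{typeF}
For every $M$ and every pattern $\Gamma$, the group $\hscr(M,\Gamma)$ has
type $\uF$.
\end{theorem}

\begin{proof}
Assume first that $\partial M$ contains no spheres. We will show that
$\hscr(M,\Gamma)$ and all the groups $\widehat F$ have type $\uF$. For
irreducible $M$ this is theorem~\ref{irrthm} and lemma~\ref{finiteext}, and
for exceptional $M$ these groups are virtually cyclic. In the remaining case
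we use $\kscr$.

A reduced complete system has a bounded number of spheres, and its pieces are
punctured copies of $S^3$ and of the $(P_i,\Gamma)$. So there are finitely
many such systems up to diffeomorphism of $(M,\Gamma)$. By
lemma~\ref{dictionary}, the action on $\kscr$ is cocompact. The stabilizer of
a simplex has finite index in that of its largest tree $T_\Sigma$, and
$\hscr(M,\Gamma,\Sigma)$ maps onto the latter.

This surjection has finite kernel. For suppose $f$ preserves $\Sigma$ and is
isotopic to the identity in $\Diff(M,\Gamma)$. After changing $f$ by an
isotopy in a collar of $\partial M$, we may assume that it is isotopic to the
identity relative to $\partial M$. Then $f$ is null, and by
theorem~\ref{kernel} it is a product of twists in $\hscr(M,\Gamma,\Sigma)$.

Cutting gives a thin homomorphism
$\hscr(M,\Gamma,\Sigma)\to\hscr(M|\Sigma,\Gamma)$, whose kernel is generated
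by twists. Removing an open ball has the same effect on the mapping class
group as marking a point. So the group of each piece is $\hscr(P,\Gamma,X)$
with $P$ irreducible, and has type $\uF$ by lemma~\ref{punctures}. It follows
from lemma~\ref{closure} and proposition~\ref{extension} that the stabilizers
have type $\uF$. By lemmas~\ref{spine} and~\ref{transitivity}, so does
$\hscr(M,\Gamma)$.

Each $F$ fixes some $T_\Sigma$, on which $\widehat F$ then acts by (S4). The
edge stabilizers are finite. A vertex stabilizer is finite or is a finite
extension of a conjugate of some $A_i$. By lemma~\ref{dictionary} the
elements of $F$ are represented by diffeomorphisms preserving $\Sigma$, so
this extension acts on $A_i$ by automorphisms induced by diffeomorphisms of
$P_i$. The action is a thin homomorphism to a group covered by
lemma~\ref{finiteext}. Hence $\widehat F$ has type $\uF$.

In general, cap the spheres in $\partial M$ with a union $D$ of balls, to get
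a manifold $M'$, and let $X$ be the set of their centers. By (S2) there is a
homomorphism
$$\hscr(M,\Gamma)\to
\hscr(M',\Gamma\cap\partial M',X)\times\hscr(D,\Gamma\cap\partial D)\ .$$
Its kernel is generated by the twists about the components of $\partial D$.
Its image contains all pairs that preserve orientation and do not permute the
balls. So it is thin. The two factors have type $\uF$ by
lemma~\ref{punctures} and theorem~\ref{irrthm}.
\end{proof}

\section{Sphere twists}
\label{twists}

Call an element of a group {\it visible} if it survives in some finite
quotient, or equivalently if it lies outside some subgroup of finite index.
An element is visible whenever a homomorphism defined on a subgroup of finite
index takes it to a visible element.

Let $N$ be a compact spin manifold carrying a principal bundle with finite
group $Q$. An {\it automorphism} of $N$ will mean an orientation-preserving
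diffeomorphism together with lifts of it to the spin structure and to the
$Q$-bundle. We write $\htil_Q(N,\Gamma)$ for the group of isotopy classes of
automorphisms preserving $\Gamma$, and omit $Q$ when it is trivial.

There are finitely many spin structures and $Q$-bundles up to isomorphism, so
the image of $\htil_Q(N,\Gamma)\to\hscr(N,\Gamma)$ has finite index. Its
kernel consists of the classes of {\it gauge transformations}, the
automorphisms covering the identity. One of these is $\epsilon$, which
interchanges the two sheets of the spin structure. When $Q$ is a quotient of
$\pi_1(N)$, we always use the corresponding connected covering as the bundle.
The gauge transformations are then the $\epsilon^az$ with $z$ central in $Q$.

\begin{lemma}\label{bordism}
Let $N$ be a closed aspherical spin manifold of dimension $d=2$ or $3$. There
is a finite quotient $Q$ of $\pi_1(N)$ such that $\epsilon$ is visible in
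$\htil_Q(N)$. If $N$ is a surface of genus at least two, $Q$ may be taken
trivial.
\end{lemma}

\begin{proof}
Surface groups and 3-manifold groups are good in the sense of Serre
(see~\cite{AFW}). In particular $H^*(N;\Z/2)$ is the direct limit of the
groups $H^*(Q;\Z/2)$ over the finite quotients $Q$ of $\pi_1(N)$. So for some
$Q$ there is a class $u\in H^d(Q;\Z/2)$ with $\langle u,[N]\rangle=1$. Since
$H^{d+2}(N;\Z/2)=0$, we may enlarge $Q$ so that $Sq^2u=0$.

The mapping torus of an automorphism carries a $Q$-bundle. It also carries a
spin structure, obtained from the one on its fibers and the bounding one on
the circle. Its bordism class defines
$$\kappa\colon\htil_Q(N)\to\Omega^{\mathrm{Spin}}_{d+1}(BQ)\ .$$
This is a homomorphism, as one sees from bundles over a pair of pants. The
target is finitely generated abelian, so it suffices to prove
$\kappa(\epsilon)\neq0$.

The class $\kappa(\epsilon)$ is the product of $[N\to BQ]$ with the
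nonbounding circle. In the Atiyah--Hirzebruch spectral sequence it is
represented by the image of $[N]$ in $E^2_{d,1}=H_d(Q;\Z/2)$. The only
differential entering this position is
$d_2\colon H_{d+2}(Q;\Z)\to H_d(Q;\Z/2)$, which is reduction modulo $2$
followed by the dual of $Sq^2$~\cite{Teichner}. The class $u$ vanishes on its
image and not on $[N]$. Thus $\kappa(\epsilon)\neq0$.

Now let $N$ be a surface of genus at least two. Let $K$ be the kernel of
$\pi_1(N)\to Q$, and put $Q'=\pi_1(N)/[K,K]K^3$. The covering group $Q$ acts
faithfully on $H_1(K;\Z/3)$, by Serre's lemma on automorphisms of Riemann
surfaces. So the center of $Q'$ maps trivially to $Q$. It follows that
$\htil_{Q'}(N)\to\htil_Q(N)$ factors through the image of $\htil_{Q'}(N)$ in
$\htil(N)$. This image has finite index, so $\epsilon$ is visible in
$\htil(N)$.
\end{proof}

\begin{proposition}\label{alternative}
Let $P$ be irreducible, with a pattern $\Gamma$ and a spin structure, and let
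$D$ be a ball in its interior. At least one of the following holds.
\begin{enumerate}
\item[{\rm(i)}] The twist about $\partial D$ is trivial in
$\hscr(P,\Gamma\rel D)$.
\item[{\rm(ii)}] For some finite quotient $Q$ of $\pi_1(P)$, the element
$\epsilon$ is visible in $\htil_Q(P,\Gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with three special cases: $P$ is closed with finite fundamental
group; $P$ is a ball and $\Gamma$ consists of parallel circles; or $P$ is a
solid torus and $\Gamma$ consists of circles essential in $\partial P$. The
pattern may be empty. In these cases $\hscr(P,\Gamma)$ is finite or virtually
infinite cyclic. The same is then true of each $\htil_Q(P,\Gamma)$, so its
nontrivial elements are visible.

The spin structure identifies the fundamental group of the oriented frame
bundle with $\pi_1(P)\times\{\pm1\}$. Let $A$ be the subgroup traced out at a
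frame in $D$ by loops in $\Diff(P,\Gamma)$. If $(1,-1)\in A$, then (i)
follows from the exact sequence of the fibration that restricts
diffeomorphisms to $D$. Otherwise, since $\pi_1(P)$ is finite or cyclic, it
has a normal subgroup $K$ of finite index such that $A$ misses
$K\times\{-1\}$. Put $Q=\pi_1(P)/K$. An isotopy from the identity to
$\epsilon$ would cover a loop with trace in $K\times\{-1\}$. So
$\epsilon\neq1$, and (ii) holds.

In all other cases we prove (ii). If $P$ is closed, it is aspherical and
lemma~\ref{bordism} applies. Otherwise let $S$ be a component of
$\partial P$. Restriction to $S$ is defined on a subgroup of finite index and
takes $\epsilon$ to $\epsilon$. If $S$ has genus at least two,
lemma~\ref{bordism} gives (ii) with $Q$ trivial.

Suppose $S$ is a sphere. Since the special cases are excluded, $S$ contains a
vertex of $\Gamma$ or at least three disc faces. Let $X$ consist of three
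points, either on one edge or in different disc faces. Similarly, if $S$ is a
torus containing a vertex or a disc face, let $X$ be one point on an edge or
in such a face. These points range over a contractible space of choices, so a
subgroup of finite index in $\htil(P,\Gamma)$ maps to $\htil(S\rel X)$. The
latter group is finite or virtually free, and $\epsilon$ is nontrivial in it
because $\pi_1(\Diff(S\rel X))=1$. Again (ii) holds with $Q$ trivial.

In the remaining case $S$ is a torus and $P$ is not a solid torus, so $S$ is
incompressible. Lemma~\ref{bordism} provides a finite quotient $\pi_1(S)/K$.
Abelian subgroups of Haken manifold groups are separable~\cite{Hamilton}, so
$\pi_1(P)$ has a finite quotient $Q$ whose kernel meets $\pi_1(S)$ inside
$K$. The automorphisms that preserve one component of the $Q$-bundle over $S$
form a subgroup of finite index. It maps to $\htil_{\pi_1(S)/K}(S)$, taking
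$\epsilon$ to $\epsilon$.
\end{proof}

We now fix a description of $M$. Start with a 3-sphere with $n+2g$ holes,
denoted $B$. Attach the once-punctured summands $P_i^\circ$ along $n$ of its
boundary spheres, and identify the others in pairs. Let $\tau_i$ be the twist
about the sphere cutting off $P_i^\circ$, with support in the interior of
$B$. Let $\rho_1,\ldots,\rho_g$ be the twists about the identified spheres.
These elements of $\hscr(M,\Gamma)$ commute and have order at most two.
Rotating $B$ about an axis through the centers of all its holes shows that
\begin{equation}\label{relation}
\tau_1\cdots\tau_n=1\ .
\end{equation}

A spin structure and a $Q$-bundle on $M$ induce such structures on each
capped piece. Indeed, they and their isomorphisms extend from a 2-sphere over
a ball, uniquely up to unique isomorphism. The next lemma adds these
structures to the splitting map of~\cite{BBS2}, at the level of path
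components.

\begin{lemma}\label{splitting}
There are a subgroup $G$ of finite index in $\htil_Q(M,\Gamma)$ and
homomorphisms $\Phi_i\colon G\to\htil_Q(P_i,\Gamma)$ with the following
property. If an automorphism $h$ covers a diffeomorphism supported in the
interior of $B$, then $h\in G$, and $\Phi_i(h)$ is the gauge transformation
that agrees with $h$ over $P_i^\circ$.
\end{lemma}

\begin{proof}
We use repeatedly that, by (S2), automorphisms agreeing outside a union of
disjoint balls are isotopic. If $P_i$ is a ball, define $\Phi_i$ by
restricting to its boundary sphere and extending over the ball. To define the
others, cap off the spheres in $\partial M$. Thus we may assume there are
none. If $M$ is now irreducible or $S^1\times S^2$, there is nothing more to
construct.

Otherwise, consider the reduced complete systems in $M$ as submanifolds
rather than isotopy classes. With the smooth topology and the inclusion order
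they form a topological poset. Boyd, Bregman, and Steinebrunner~\cite{BBS}
proved that the realization $Z$ of its nerve is contractible.

Let $M_\Sigma$ be the union of the capped pieces of $M|\Sigma$ other than
3-spheres, and let $P=\coprod P_i$. Let $E(\Sigma)$ be the set of isotopy
classes of isomorphisms $P\to M_\Sigma$ of manifolds with pattern, spin
structure, and $Q$-bundle. If $\Sigma\subset\Sigma'$, each piece that
contributes to $M_{\Sigma'}$ lies in a component of $M_\Sigma$ as the
complement of a union of balls. These inclusions extend to an isomorphism
$M_{\Sigma'}\to M_\Sigma$, unique up to isotopy. The resulting bijections
$E(\Sigma')\to E(\Sigma)$ are compatible with composition and with transport
by ambient isotopies. So the sets $E(\Sigma)$ are the fibers of a covering
space of $Z$.

This covering is trivial, so $\htil_Q(P,\Gamma)$ acts simply transitively on
its set of components. The automorphisms of $M$ act continuously on the
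covering, so $\htil_Q(M,\Gamma)$ also acts on this set. The two actions
commute. Choosing a component therefore gives a homomorphism
$\Phi\colon\htil_Q(M,\Gamma)\to\htil_Q(P,\Gamma)$.

Take a reduced complete system $\Sigma_0$ among the boundary spheres of $B$,
and choose the component containing the isomorphism $P\to M_{\Sigma_0}$ that
is the identity on each $P_i^\circ$. For an automorphism preserving
$\Sigma_0$, the value of $\Phi$ is then obtained by cutting and capping. Let
$G$ be the preimage of the subgroup that preserves each $P_i$, and let the
$\Phi_i$ be the coordinates of $\Phi$.
\end{proof}

\begin{theorem}\label{twistsvisible}
Every nontrivial element of the subgroup of $\hscr(M,\Gamma)$ generated by
the $\tau_i$ and $\rho_j$ is visible.
\end{theorem}

\begin{proof}
Suppose $f=\prod\tau_i^{a_i}\prod\rho_j^{b_j}$ is not visible. Then it acts
trivially on the finite set of spin structures. A twist changes a spin
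structure by the class in $H^1(M;\Z/2)$ dual to its sphere
(compare~\cite{BBP}). These classes vanish for the $\tau_i$ and are
independent for the $\rho_j$. So each $b_j$ is even, and
$f=\prod\tau_i^{a_i}$. By (\ref{relation}) we may assume $n\geq2$.

Fix a spin structure on $M$, and let $J$ be the set of $i$ with
$\tau_i\neq1$. For $i\in J$, alternative (i) of
proposition~\ref{alternative} fails for $P_i$, so there is a quotient $Q_i$
of $A_i$ as in (ii). For $i\notin J$ put $Q_i=1$. Map $\pi$ onto
$Q=\prod Q_i$ using these quotients and killing the free factor. The bundle
over $P_i$ is the product of the $Q_i$-covering and a trivial bundle, so
$$\htil_Q(P_i,\Gamma)=\htil_{Q_i}(P_i,\Gamma)\times\prod_{j\neq i}Q_j\ .$$
Choose a subgroup $\Lambda_i$ of finite index in the first factor, with
$\epsilon\notin\Lambda_i$ when $i\in J$. Then
$\Lambda=\bigcap\Phi_i^{-1}(\Lambda_i\times1)$ has finite index in
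$\htil_Q(M,\Gamma)$. Its image in $\hscr(M,\Gamma)$ has finite index, and so
contains $f$.

The twist $\tau_i$ lifts to an automorphism $\til\tau_i$ that equals
$\epsilon$ over $P_i^\circ$ and the identity over the other $P_j^\circ$. Thus
$\Lambda$ contains an element $h=\epsilon^az\prod\til\tau_i^{\,a_i}$ with $z$
central in $Q$. By lemma~\ref{splitting}, $\Phi_i(h)=\epsilon^{a+a_i}z$.
Since this lies in $\Lambda_i\times1$, the $j$th coordinate of $z$ is trivial
for all $j\neq i$. As $n\geq2$, we get $z=1$. It follows that $a+a_i$ is even
for each $i\in J$. Therefore $f=(\tau_1\cdots\tau_n)^a=1$.
\end{proof}

\section{The Virtual Geometric Finiteness Conjecture}
\label{conjecture}

It remains to detect the mapping classes that are not products of twists. We
use the theorem of Antol\'{\i}n, Minasyan, and Sisto~\cite{AMS} that
$\Out(\pi_1(N))$ is residually finite for every compact 3-manifold $N$.

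\begin{proposition}\label{invisible}
An element of $\hscr(M,\Gamma)$ that is not visible is represented by a null
diffeomorphism.
\end{proposition}

\begin{proof}
Such an element preserves orientation. By lemma~\ref{surfacerf} it has a
representative $f$ that is the identity on $\partial M$. For each component
$S$ of $\partial M$, choose $Y_S\subset S$ as follows.
\begin{enumerate}
\item[(a)] If $S$ is not a torus, or if $\Gamma\cap S=\emptyset$, put
$Y_S=S$.
\item[(b)] If $S$ is a torus and $\Gamma\cap S$ is a nonempty union of
essential circles, let $Y_S$ be an annular neighborhood of one of them.
\item[(c)] Otherwise $S$ is a torus containing a vertex or a disc face. Let
$Y_S$ be a small disc around the vertex or in the face.
\end{enumerate}
Let $Y$ be the union of the $Y_S$, and $\til Y$ its preimage in $\til M$. We
claim that $f$ has a lift $\til f$ that commutes with $\pi$ and preserves each
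component of $\til Y$.

By~\cite{AMS}, $f$ is trivial in $\Out(\pi)$, so some lift commutes with
$\pi$. This proves the claim if each $Y_S$ has connected preimage. If not,
let $N$ be the double of $M$ along $Y$. Once the circles, vertices, and faces
in (b) and (c) are chosen, $Y$ ranges over a contractible space. So doubling
defines a homomorphism from a subgroup of finite index in $\hscr(M,\Gamma)$
to $\Out(\pi_1(N))$. By~\cite{AMS} again, the double of $f$ has a lift $h$ to
$\til N$ that commutes with $\pi_1(N)$.

Since $M$ is a retract of $N$, the preimage of $Y$ cuts $\til N$ into copies
of $\til M$. Every vertex of the dual tree has valence at least two. If the
tree is not a line, $h$ acts trivially on it by (S4). If it is a line, then
$Y$ is connected and some element of $\pi$ acts as a reflection. In that case
$h$ is a translation commuting with a reflection, so again it acts trivially.
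Restricting $h$ to a copy of $\til M$ proves the claim.

Let $\til S$ be a component of the preimage of $S$, with stabilizer
$\pi_S\subset\pi$. On $\til S$, the map $\til f$ agrees with a central
element $z$ of $\pi_S$ that preserves each component of $\til Y\cap\til S$.
If $S$ is a sphere or $Y_S$ is a disc, then $z=1$. Suppose $S$ has genus at
least two. By the Loop Theorem, $\pi_S$ is the fundamental group of a
compression body with outer boundary $S$. So it is $\pi_1(S)$ or a nontrivial
free product, and again $z=1$.

In the remaining cases $S$ is a torus and $z$ is represented by a loop in
$Y_S$. This loop is the trace of a loop of rotations of $S$ preserving
$\Gamma\cap S$. Extend the reverse loop of rotations to an isotopy supported
in a collar of $S$. Changing $f$ by this isotopy makes $z=1$. After this is
done for each such torus, $\til f$ is the identity on $\partial\til M$.
\end{proof}

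\begin{theorem}\label{main}
Let $M$ be a compact orientable 3-manifold. For every pattern $\Gamma$ and
every boundary pattern $\m$, the groups $\hscr(M,\Gamma)$ and $\hscr(M,\m)$
are residually finite and of type $\uF$. In particular they are virtually
torsionfree, and all their torsionfree subgroups of finite index are
geometrically finite.
\end{theorem}

\begin{proof}
Both properties pass to subgroups of finite index, so it suffices to treat
$\hscr(M,\Gamma)$. It has type $\uF$ by theorem~\ref{typeF}. If $M$ is
exceptional, the group is finite. Otherwise the boundary spheres of $B$
contain a reduced complete system. By proposition~\ref{invisible} and
theorem~\ref{kernel}, an element that is not visible is a product of the
$\tau_i$ and $\rho_j$. By theorem~\ref{twistsvisible} it is trivial. The last
assertion is lemma~\ref{vtf}.
\end{proof}

Lemma~\ref{reltrick} now gives the statement in the introduction.

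\begin{corollary}\label{relW}
Let $M$ be a compact orientable 3-manifold and let $W$ be any compact
subsurface of $\partial M$, possibly empty. Then $\hscr(M\rel W)$ is
residually finite and of type $\uF$. In particular it has torsionfree
subgroups of finite index, and all of them are geometrically finite.
\end{corollary}

\begin{corollary}
Each of the groups $\hscr(M,\m)$ and $\hscr(M\rel W)$ has finitely many
conjugacy classes of finite subgroups. The normalizer and the centralizer of
each finite subgroup are virtually geometrically finite.
\end{corollary}

\begin{proof}
Every finite subgroup fixes a cell of a cocompact model, which gives the
first assertion. Its normalizer has type $\uF$ by lemma~\ref{closure} and
proposition~\ref{extension}, is residually finite, and contains the
centralizer with finite index. Apply lemma~\ref{vtf}.
\end{proof}

\end{document}
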